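\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb C}
\def\D{\mathbb D}
\def\B{\mathbb B}
\def\db{\bar\partial}
\def\ddb{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Bounded projections and Poincar\'e series]
{Bounded projections and Poincar\'e series for integrable holomorphic sections on manifolds with bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integrable holomorphic sections of a line bundle with curvature $\omega>0$ over a complex manifold with a volume form $dV$, assuming bounded geometry. If $\Ric(dV)\geq-\omega/2$, we show that these sections form a complemented subspace of $L^1$, and that the Poincar\'e series operator of every properly discontinuous group of symmetries has a bounded linear right inverse. The constant $1/2$ is the best one valid in all dimensions. In particular, on a compact manifold with ample canonical bundle, every pluricanonical form of weight $m\geq2$ is a Poincar\'e series from any given covering. This range of $m$ is optimal; the general result of Lu--Zelditch requires $m$ to be sufficiently large. Moreover, the Bergman space $A^p$ of any holomorphically homogeneous regular domain is isomorphic to $\ell^p$ for $0<p\leq1$. The method also gives $L^p$ estimates for the $\db$ equation in every degree for $1\leq p<2$.
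\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Let $\D$ be the unit disc and $d\lambda$ Lebesgue measure. The Bergman space $A^1(\D)$ consists of the holomorphic functions in $L^1(\D)$. Although the Bergman projection is unbounded on $L^1(\D)$, the formula
\begin{equation}\label{disc}
Pf(z)=\frac3\pi\int_{\D}\frac{(1-|w|^2)^2}{(1-z\bar w)^4}f(w)\,d\lambda(w)
\end{equation}
defines a bounded projection onto $A^1(\D)$. Two classical theorems rest on projections of this kind. The first, due to Lindenstrauss and Pe\l czy\'nski \cite{LP}, says that $A^1(\D)$ is isomorphic to $\ell^1$. The second is the {\it completeness theorem for Poincar\'e series}, proved for arbitrary Fuchsian groups $\Gamma$ by Bers \cite{Bers}: {\it if $m\geq2$, then every integrable automorphic form $F(z)\,dz^m$ can be written as
$$F(z)=\sum_{\gamma\in\Gamma}f(\gamma z)\gamma'(z)^m$$
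with $f$ holomorphic and $\int_{\D}|f|(1-|z|^2)^{m-2}d\lambda<\infty$.}

In several variables, both theorems extend to domains on which an explicit kernel replaces \eqref{disc}. See Forelli--Rudin \cite{FR} for the ball, and Coifman--Rochberg \cite{CR} and Earle \cite{E} for bounded symmetric domains. Koll\'ar \cite[Chapter 7]{K} studied the completeness problem on general coverings. He obtained completeness under hypotheses on the behaviour of the Bergman projection on $L^1$ and $L^\infty$, and these are hard to verify outside the symmetric case. Lu and Zelditch then proved the following.

\smallskip
\noindent{\bf Theorem A\,}(\cite{LZ}){\bf.} {\it Let $E$ be a positive line bundle over a compact complex manifold $Y$. For all sufficiently large $m$, every holomorphic section of $E^m$ is the Poincar\'e series of an integrable holomorphic section on the universal covering of $Y$.}
\smallskip

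The proof compares the decay $e^{-c\sqrt m\,d(x,y)}$ of the Bergman kernel with the exponential volume growth of the covering; see also Ma--Marinescu \cite{MM} for manifolds with bounded geometry. This comparison gives nothing for small $m$. The problem that remains is whether, for powers of an ample canonical bundle, completeness holds in the classical range $m\geq2$. The critical case $m=2$ is also the case of the unweighted space $A^1$, since an integrable function on a domain is the same as an integrable section of the square of the canonical bundle.

We answer this question affirmatively, in the following setting. Let $X$ be a connected complex manifold of dimension $n$. Let $E$ be a holomorphic line bundle over $X$ with a smooth Hermitian metric whose curvature form $\omega$ is positive, and let $dV$ be a smooth positive volume form. If locally $|e|^2=e^{-\varphi}$ for a holomorphic frame $e$, and $dV=v\,d\lambda$, then
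$$\omega=\ddb\varphi,\qquad \Ric(dV)=-\ddb\log v.$$
We assume that $(X,E,dV)$ has {\it bounded geometry} with a constant $\Lambda$ (Definition \ref{bg} below). Our curvature condition is
\begin{equation}\label{curv}
\Ric(dV)\geq-\frac p2\,\omega .
\end{equation}

Let $\Gamma$ be a group of biholomorphisms of $X$, possibly trivial, which acts properly discontinuously. We assume that its action lifts to $E$ and preserves the metric and $dV$. Denote by $L^p(X/\Gamma,E)$ the space of invariant sections with $\|F\|_p^p=\int_{X/\Gamma}|F|^pdV<\infty$, and by $A^p(X/\Gamma,E)$ its holomorphic elements. For $0<p\leq1$ the Poincar\'e series
$$\Theta f=\sum_{\gamma\in\Gamma}\gamma\cdot f$$
maps $A^p(X,E)$ into $A^p(X/\Gamma,E)$, with $\|\Theta f\|_p\leq\|f\|_p$. Our main result is as follows.

\begin{theorem}\label{main}
Suppose that $(X,E,dV)$ has bounded geometry and satisfies \eqref{curv} with $0<p\leq1$. If $p<1$, suppose also that $\Gamma$ is trivial or that $X/\Gamma$ is compact. Then there are $g_\mu\in A^p(X,E)$ with $\|g_\mu\|_p\leq1$, and linear functionals $a_\mu$, such that
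\begin{equation}\label{atoms}
F=\Theta\Big(\sum_\mu a_\mu(F)g_\mu\Big),\qquad \sum_\mu|a_\mu(F)|^p\leq C\|F\|_p^p
\end{equation}
for every $F\in A^p(X/\Gamma,E)$. Moreover,

$(1)$ $\Theta$ maps $A^p(X,E)$ onto $A^p(X/\Gamma,E)$ and has a bounded linear right inverse;

$(2)$ $A^p(X/\Gamma,E)$ is finite dimensional or isomorphic to $\ell^p$;

$(3)$ if $p=1$, there is a projection of $L^1(X/\Gamma,E)$ onto $A^1(X/\Gamma,E)$ whose norm is bounded in terms of $n$ and $\Lambda$.
\end{theorem}

For a form $f=g\,(dz_1\wedge\dots\wedge dz_n)^m$, the measure $|g|^{2/m}d\lambda$ does not depend on the coordinates. We write $\int|f|^{2/m}$ for its total mass. Theorem \ref{main} solves the completeness problem with this intrinsic integrability condition.

\begin{theorem}\label{cover}
Let $Y$ be a compact complex manifold with ample canonical bundle $K_Y$, let $\pi:X\to Y$ be any connected unramified covering, and let $m\geq2$. For every $F\in H^0(Y,K_Y^m)$ there is $f\in H^0(X,K_X^m)$, depending linearly on $F$, such that
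$$F(y)=\sum_{\pi(x)=y}f(x),\qquad \int_X|f|^{2/m}\leq C\int_Y|F|^{2/m}.$$
The constant $C$ depends only on $Y$ and $m$. The form $f$ is also integrable with respect to metrics pulled back from $Y$.
\end{theorem}

A bounded domain $D\subset\C^n$ is {\it holomorphically homogeneous regular} \cite{LSY,Y} if there is $s>0$ such that each $x\in D$ admits an injective holomorphic map $\Phi_x$ of $D$ into the unit ball $\B$ with $\Phi_x(x)=0$ and $\Phi_x(D)\supset s\B$. Examples are bounded homogeneous domains, Teichm\"uller spaces, bounded domains covering a compact manifold, and all bounded convex domains \cite{KZ}. No boundary smoothness is required. Let $K_D(z)$ be the Bergman kernel on the diagonal.

\begin{theorem}\label{domain}
Let $D\subset\C^n$ be holomorphically homogeneous regular.

$(1)$ The Bergman space $A^1(D)$ is complemented in $L^1(D)$, and $A^p(D)$ is isomorphic to $\ell^p$ for $0<p\leq1$.

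$(2)$ For every discrete $\Gamma\subset{\rm Aut}(D)$ and every $m\geq2$, the conclusions of Theorem \ref{main} with $p=1$ hold for automorphic forms $F\,(dz_1\wedge\dots\wedge dz_n)^m$ with the norm $\int_{D/\Gamma}|F|K_D^{1-m/2}d\lambda$.
\end{theorem}

We make no use of the $L^1$ behaviour of the Bergman projection. The proof of Theorem \ref{main} has three steps.

The first step is to construct, for one fixed large $k$, peak sections $S$ of $E^k$ for which the very small power $|S|^{p/k}$ is integrable. We start from the peak sections of Tian \cite{T}. We then use the sections already constructed as the weight in the next $\db$ problem, and apply H\"older's inequality. This device comes from the $L^{2/m}$ extension theorem of Berndtsson and P\u aun \cite{BP}. Here it uses up all the curvature allowed by \eqref{curv}. The new point is that the peak sections at neighbouring points restore enough positivity, where it is needed, for the iteration to continue indefinitely.

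The second step applies the algorithm of Rubio de Francia \cite{R} to these sections. It shows that any summable data have an integrable majorant which is a uniformly positive weight for H\"ormander's estimate.

In the last step we solve $\db$ equations with a different weight near each point. The resulting errors are cancelled by a descent through all degrees of forms, based on the elementary forms of Whitney \cite{W}.

\begin{remark}\label{rem-all}
If $X/\Gamma$ is compact and \eqref{curv} holds with $p=1$, a single projection is bounded on $L^s(X,E)$ for all $1\leq s\leq\infty$; see Proposition \ref{alls}. Without compactness we obtain no projection for $p>1$. Our constants depend on $\Lambda$, and we do not treat arbitrary pseudoconvex domains.
\end{remark}

\begin{remark}\label{rem-sharp}
There is no completeness theorem for $m=1$, and the constant $p/2$ in Theorem \ref{main} cannot be replaced by a larger one independent of $n$. We explain this in Section \ref{sec-sharp}.
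\end{remark}

The same majorants apply to the $\db$ equation. In one variable, weighted $L^p$ estimates with $p\leq2$ go back to Forn\ae ss--Sibony \cite{FS} and Berndtsson \cite{B}. We measure forms with the metric $\omega$.

\begin{theorem}\label{dbar}
Suppose that $(X,E,dV)$ has bounded geometry and satisfies \eqref{curv} with $1\leq p<2$. Let $1\leq q\leq n$. Every $\db$-closed $E$-valued $(0,q)$-form $f\in L^p$ can be written as $f=\db u$ with $\|u\|_p\leq C(n,p,\Lambda)\|f\|_p$.
\end{theorem}

Theorem \ref{main} is proved in Section \ref{sec-main}, Theorems \ref{cover} and \ref{domain} in Section \ref{sec-app}, and Theorem \ref{dbar} in Section \ref{sec-dbar}. Unless we say otherwise, the constants implied by $\lesssim$ and $\approx$ depend only on $n$, $p$ and $\Lambda$.

\section{Integrable holomorphic sections on manifolds with bounded geometry}\label{sec-main}

\subsection{Preliminaries}
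Put $\beta=\ddb|z|^2$.

\begin{definition}\label{bg}
The triple $(X,E,dV)$ has bounded geometry with constant $\Lambda$ if every $x\in X$ has a neighbourhood $U_x$, a biholomorphism $z:U_x\to\D^n$ with $z(x)=0$, and a holomorphic frame $e$ of $E$ over $U_x$ with $|e|^2=e^{-\varphi}$, such that
$$\Lambda^{-1}|z|^2\leq\varphi\leq\Lambda|z|^2,\qquad \Lambda^{-1}\beta\leq\omega\leq\Lambda\beta,\qquad \Lambda^{-1}d\lambda\leq dV\leq\Lambda\,d\lambda .$$
\end{definition}

Write $U_x(t)=z^{-1}(t\D^n)$. Let $d$ be the distance of $\omega$ and $B(x,t)$ its balls. There are constants $0<r<R$, depending on $n$ and $\Lambda$, with
\begin{equation}\label{balls}
B(x,8rt)\subset U_x(t)\subset B(x,Rt),\qquad 0<t\leq1 .
\end{equation}
In particular, $\omega$ is a complete K\"ahler metric, and balls of radius $t\leq 8r$ have volume comparable to $t^{2n}$. Take a maximal $r/2$-separated set and join points at distance at most $3r/2$. The resulting graph has bounded degree, and every geodesic can be followed by a path in it. Hence $V(B(x,T))\lesssim e^{CT}$, and
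\begin{equation}\label{count}
\#Z\lesssim t^{-2n}e^{CT}\quad\text{for every $t$-separated }Z\subset B(x,T),\quad 0<t\leq r.
\end{equation}

The submean value inequality in the chart gives, for $a>0$, $0<t\leq1$ and a holomorphic section $S$ of $E^k$ over $U_x(t)$,
\begin{equation}\label{mean}
|S(x)|^a\lesssim t^{-2n}e^{akn\Lambda t^2/2}\int_{U_x(t)}|S|^adV .
\end{equation}
The same holds for a finite vector of sections.

We use H\"ormander's estimate in the following form. It is \cite[Chapter VIII, Theorem 6.1]{D}, applied to $(n,q)$-forms with values in $L\otimes K_X^{-1}$, where $K_X^{-1}$ carries the metric defined by $dV$.

\begin{lemma}\label{horm}
Let $L$ be a holomorphic line bundle over $X$ with a smooth Hermitian metric of curvature $c(L)$. Suppose that $c(L)+\Ric(dV)\geq\kappa\omega$ for a continuous function $\kappa>0$. Let $q\geq1$, and let $f\in L^2$ be a $\db$-closed $L$-valued $(0,q)$-form with $\int\kappa^{-1}|f|^2dV<\infty$. Then $f=\db u$ with
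$$\int_X|u|^2dV\leq\int_X\kappa^{-1}|f|^2dV .$$
\end{lemma}

Finally, let $S=(S_a)$ be a finite or countable family of holomorphic sections of $E^k$ such that $|S|^2=\sum|S_a|^2$ converges uniformly. Then $|S|^2$ is smooth. Writing $S_a=s_ae^k$, we define
$$\mathcal W(S)=e^{-2k\varphi}\sum_{a<b}i\,(s_a\partial s_b-s_b\partial s_a)\wedge\overline{(s_a\partial s_b-s_b\partial s_a)} .$$
This semipositive form is independent of the frame, and it increases when sections are added to the family. By Lagrange's identity,
\begin{equation}\label{FS}
k\omega+\ddb\log|S|^2=\frac{\mathcal W(S)}{|S|^4}\qquad\text{where }S\neq0 .
\end{equation}

\subsection{Construction of peak sections with an integrable root}

In this subsection and the next, \eqref{curv} holds with some $0<p<2$.

\begin{definition}
A peak system of degree $k$ at $x$ is a vector $S=(S_0,\dots,S_n)$ of holomorphic sections of $E^k$ over $X$ such that $|S|\leq n+2$ on $X$, while
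$$|S|\geq\frac12\quad\text{and}\quad\mathcal W(S)\geq\frac{\omega}{2\Lambda}\qquad\text{on }U_x(1/k).$$
\end{definition}

Fix $\rho\in C_c^\infty(\frac12\D^n)$ with $0\leq\rho\leq1$ and $\rho=1$ on $\frac14\D^n$. In the chart at $x$, put $\rho_x=\rho(z)$ and
$$M_x=(1,z_1,\dots,z_n)\,e^k .$$
Then $|M_x|^2\leq(n+1)e^{-k|z|^2/\Lambda}$, and so
\begin{equation}\label{small}
\int_X|\db(\rho_xM_x)|^2dV\lesssim e^{-k/(16\Lambda)} .
\end{equation}

\begin{lemma}\label{pert}
Let $k$ be large in terms of $n$ and $\Lambda$. If $S=\rho_xM_x-u$ is holomorphic on $X$ and $\int_X|u|^2dV\leq e^{-k/(32\Lambda)}$, then $S$ is a peak system at $x$.
\end{lemma}

\begin{proof}
Let $y\in X$. We apply \eqref{mean} on $U_y(1/k)$, which has diameter $O(1/k)$. If this set lies in $U_x(1/4)$, then $S-M_x=-u$ is holomorphic on it, and
$$|S(y)-M_x(y)|^2\lesssim k^{2n}e^{-k/(32\Lambda)}.$$
Otherwise it is disjoint from $U_x(1/8)$, and $|S(y)|^2\lesssim k^{2n}e^{-k/(64\Lambda)}$. In both cases $|S(y)|\leq n+2$.

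The first case applies to every $y\in U_x(2/k)$, and on this set $e^{-k\varphi}=1+O(1/k)$. By Cauchy's estimates, the coefficients of $S-M_x$ in the frame $e^k$ are exponentially small on $U_x(1/k)$, together with their first derivatives. Thus $|S|\geq1-o(1)$ there. The terms with $a=0$ give $\mathcal W(S)\geq(1-o(1))\beta$, which completes the proof.
\end{proof}

\begin{proposition}\label{peak}
There are $k=k(n,\Lambda)\geq2$ and $N=N(n,p,\Lambda)$ such that every $x\in X$ has a peak system $S$ of degree $k$ with
$$\int_X|S|^{p/k}dV\leq N .$$
\end{proposition}

\begin{proof}
Put $\theta=p/(2k)\leq1/2$. We say that $Q(\sigma,N)$ holds if every $x$ has a peak system $S$ of degree $k$ with
$$\int_X|S|^{2\theta}e^{-\sigma d(x,\cdot)}dV\leq N .$$
Until $k$ is fixed, the implicit constants depend only on $n$ and $\Lambda$.

\smallskip
Step 1: the initial systems. We have $k\omega+\Ric(dV)\geq\omega$. By \eqref{small} and Lemma \ref{horm}, we can solve $\db u=\db(\rho_xM_x)$ with $\int|u|^2dV\lesssim e^{-k/(16\Lambda)}$. For large $k$, Lemma \ref{pert} then gives a peak system at every point. Peak systems are bounded and the volume growth is at most exponential. Hence $Q(\sigma_0,N_0)$ holds for some $\sigma_0$ and $N_0$ depending on $n$ and $\Lambda$.

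\smallskip
Step 2: improvement of the decay. We show that, for $0<\sigma\leq\sigma_0$,
\begin{equation}\label{step}
Q(\sigma,N)\ \Longrightarrow\ Q\big((1-\theta)\sigma,\,C_1N^{1-\theta}\big),
\end{equation}
where $C_1$ is independent of $\sigma$ and $N$.

Let $(y_j)$ be a maximal $r/k$-separated set. By \eqref{balls}, the sets $V_j=U_{y_j}(1/k)$ cover $X$. Let $S^j$ be the system at $y_j$ given by $Q(\sigma,N)$. Fix $x$ and let $I=\{j:d(x,y_j)\leq2R\}$, so that $\#I\lesssim k^{2n}$ by \eqref{count}. Put $\epsilon_j=1$ for $j\in I$. For $j\notin I$ choose $\epsilon_j>0$ with
$$\sum_{j\notin I}\epsilon_j^\theta e^{\sigma_0d(x,y_j)}\leq1 .$$
Define $W=\sum_j\epsilon_j|S^j|^2$ and $\Omega=k\omega+\ddb\log W$. On all of $X$ we have $0<W\lesssim k^{2n}$, and $\Omega>0$ by \eqref{FS}. The sets $V_j$ with $j\in I$ cover $U_x$, so
\begin{equation}\label{local}
W\geq\frac14\quad\text{and}\quad\Omega\gtrsim k^{-4n}\omega\qquad\text{on }U_x .
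\end{equation}

Multiply the metric of $E^k$ by $W^{\theta-1}$. The new curvature is
$$k\omega+(1-\theta)(\Omega-k\omega)=\frac p2\,\omega+(1-\theta)\Omega .$$
By \eqref{curv}, its sum with $\Ric(dV)$ is at least $\Omega/2$. Since $\db(\rho_xM_x)$ is supported in $U_x$, Lemma \ref{horm}, \eqref{small} and \eqref{local} give a solution of $\db u=\db(\rho_xM_x)$ with
$$\int_X|u|^2W^{\theta-1}dV\lesssim k^{4n}e^{-k/(16\Lambda)} .$$
Consequently $\int_X|u|^2dV\lesssim k^{6n}e^{-k/(16\Lambda)}$. These bounds involve neither $\sigma$ nor $N$. We may therefore fix $k=k(n,\Lambda)$ so that $S=\rho_xM_x-u$ is a peak system at $x$, by Lemma \ref{pert}.

We also have $\int|S|^2W^{\theta-1}dV\lesssim1$. By H\"older's inequality,
$$\int_X|S|^{2\theta}e^{-(1-\theta)\sigma d(x,\cdot)}dV\leq\Big(\int_X|S|^2W^{\theta-1}dV\Big)^{\theta}\Big(\int_XW^\theta e^{-\sigma d(x,\cdot)}dV\Big)^{1-\theta}.$$
Since $W^\theta\leq\sum_j\epsilon_j^\theta|S^j|^{2\theta}$, the last integral is at most
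$$N\sum_j\epsilon_j^\theta e^{\sigma d(x,y_j)}\leq N\big(e^{2R\sigma_0}\#I+1\big).$$
This proves \eqref{step}.

\smallskip
Step 3: passage to the limit. Put $N=\max(N_0,C_1^{1/\theta})$. By induction, $Q((1-\theta)^l\sigma_0,N)$ holds for every $l$. For fixed $x$ the corresponding systems are uniformly bounded. By Montel's theorem a subsequence converges locally uniformly, together with its derivatives. The limit is a peak system at $x$, and Fatou's lemma gives the required bound.
\end{proof}

\subsection{Integrable majorants and weighted estimates}

Given $\varepsilon>0$, we call a function $A$ on $X$ {\it admissible} if it is smooth, positive and integrable, and
$$\ddb\log A\geq-\Big(\frac p2-\varepsilon\Big)\omega .$$
Locally this says that $\log A+(p/2-\varepsilon)\varphi$ is plurisubharmonic. Hence finite sums and positive multiples of admissible functions are admissible.

\begin{proposition}\label{major}
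There is $\varepsilon=\varepsilon(n,p,\Lambda)>0$ with the following property. For any points $x_l\in X$ and numbers $c_l\geq0$ with $0<\sum c_l<\infty$, there is an admissible $A$ such that
$$A\geq c_l\ \text{ on }B(x_l,R)\ \text{ for all }l,\qquad \int_XA\,dV\lesssim\sum_lc_l .$$
\end{proposition}

\begin{proof}
We keep $k$, $\theta$, $y_j$ and $V_j$ from the last proof. Now let $S^j$ be the system at $y_j$ given by Proposition \ref{peak}, and set
$$T_{ij}=\sup_{V_i}|S^j|^{2\theta}.$$
By \eqref{mean} and \eqref{count}, $\sum_iT_{ij}\lesssim\int|S^j|^{2\theta}dV\leq N$. So the matrix $T$ acts on $\ell^1$ with norm at most some $C_2=C_2(n,p,\Lambda)$.

Each ball $B(x_l,R)$ meets a bounded number of the $V_j$. We can thus choose a strictly positive sequence $a$ with $\|a\|_{\ell^1}\lesssim\sum c_l$, and with $a_j\geq c_l$ whenever $V_j$ meets $B(x_l,R)$. Put
$$b=\sum_{h\geq0}(2C_2)^{-h}T^ha .$$
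Then $b\geq a$, $\|b\|_{\ell^1}\leq2\|a\|_{\ell^1}$ and $Tb\leq2C_2b$. Define
$$W=\sum_jb_j^{1/\theta}|S^j|^2,\qquad A=2W^\theta .$$
Since $W^\theta\leq\sum_jb_j|S^j|^{2\theta}$, we have $\int A\,dV\leq2N\|b\|_{\ell^1}$ and
$$\tfrac12b_i\leq W^\theta\leq(Tb)_i\leq2C_2b_i\qquad\text{on }V_i .$$
This gives the lower bound for $A$. Moreover, by \eqref{FS}, on $V_i$ we have
$$k\omega+\ddb\log W\geq\frac{b_i^{2/\theta}\,\mathcal W(S^i)}{W^2}\geq\frac{(2C_2)^{-2/\theta}}{2\Lambda}\,\omega .$$
As $\theta k=p/2$, the function $A$ is admissible with $\varepsilon=\theta(2C_2)^{-2/\theta}/(2\Lambda)$.
\end{proof}

From now on $\varepsilon$ has this value. For an admissible $A$ and an $E$-valued form $u$, put
$$\|u\|_A^2=\int_X|u|^2A^{1-2/p}dV .$$
H\"older's inequality gives
\begin{equation}\label{holder}
\|u\|_p\leq\|u\|_A\Big(\int_XA\,dV\Big)^{1/p-1/2}.
\end{equation}

\begin{lemma}\label{solve}
Let $A$ be admissible and $q\geq1$. Let $f$ be a $\db$-closed $E$-valued $(0,q)$-form with $\|f\|_A<\infty$. Then $\db u=f$ has a unique solution of least norm $\|u\|_A$. It depends linearly on $f$, and $\|u\|_A\lesssim\|f\|_A$.
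\end{lemma}

\begin{proof}
Multiply the metric of $E$ by $A^{1-2/p}$. The new curvature is
$$\omega+\Big(\frac2p-1\Big)\ddb\log A\geq\frac p2\,\omega+\Big(\frac2p-1\Big)\varepsilon\omega .$$
By \eqref{curv}, Lemma \ref{horm} applies with the constant $\kappa=(2/p-1)\varepsilon$. The solution of least norm is the one orthogonal to $\ker\db$.
\end{proof}

\subsection{Decomposition of holomorphic sections via Whitney forms}

We now assume the hypotheses of Theorem \ref{main}. The quotient $X/\Gamma$ may have thin parts, so we first construct a suitably weighted partition of unity.

Choose a maximal family $(x_j)_{j\in J_0}$ with $d(\gamma x_j,x_{j'})\geq r$ for all $\gamma\in\Gamma$ and $j\neq j'$. Let $J=\Gamma\times J_0$, and identify $J_0$ with $\{1\}\times J_0$. The group $\Gamma$ acts freely on $J$. For $i=(\gamma,j)$ put $x_i=\gamma x_j$. Let $U_i$, $D_i$, $\rho_i$ and $e_i$ be the translates by $\gamma$ of $U_{x_j}$, $U_{x_j}(1/2)$, $\rho_{x_j}$ and the frame at $x_j$. Define
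$$\nu(x)=\#\{\gamma:d(\gamma x,x)<r\},\qquad t_i=\frac1{\nu(x_i)},\qquad\chi_i=\frac{\rho_i}{\sum_l\rho_l}.$$

\begin{lemma}\label{part}
The $\chi_i$ form a locally finite $\Gamma$-equivariant partition of unity, and
$$|\chi_i|+|d\chi_i|\lesssim t_i,\qquad \sum_{i:\,d(x_i,x)\leq2R}t_i\lesssim1\quad(x\in X).$$
If $\Gamma$ is trivial or $X/\Gamma$ is compact, then $\nu$ is bounded.
\end{lemma}

\begin{proof}
Let $T\geq r$ and $d(x,y)\leq T$. If $d(\gamma x,x)\leq T$, then $d(\gamma y,y)\leq3T$. By \eqref{count}, the closed ball of radius $3T$ about $y$ is covered by $C_T$ balls of radius $r/2$. If $\gamma y$ and $\gamma'y$ lie in the same one, then $d(\gamma^{-1}\gamma'y,y)<r$. Therefore
\begin{equation}\label{orbit}
\#\{\gamma:d(\gamma x,x)\leq T\}\leq C_T\,\nu(y).
\end{equation}
So $\nu$ has comparable values at points a bounded distance apart. Since $\nu$ is invariant, the last assertion follows.

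By \eqref{count}, a bounded number of the orbits $\Gamma x_j$ come within distance $2R$ of $x$. By \eqref{orbit}, each of them accounts for $O(\nu(x))$ indices $i$ with $d(x_i,x)\leq2R$, and $t_i\approx1/\nu(x)$ for these indices. This proves the second inequality.

By maximality there is $i$ with $d(x_i,x)<r$. If $d(\gamma x,x)<r$, then $d(\gamma x_i,x)<2r$, so $\rho_{\gamma i}(x)=1$ by \eqref{balls}. Hence $\sum_l\rho_l(x)\geq\nu(x)$. Also $\sum_l|d\rho_l(x)|\lesssim\nu(x)$, and the first inequality follows.
\end{proof}

When $p<1$, we allow the constants below to depend on $\sup\nu$. In that case $t_i\approx1$.

For $\sigma=(i_0,\dots,i_q)\in J^{q+1}$, put $D_\sigma=D_{i_0}\cap\dots\cap D_{i_q}$ and $t_\sigma=t_{i_0}\cdots t_{i_q}$. We write $l\sigma=(l,i_0,\dots,i_q)$. The Whitney form
$$w_\sigma=q!\sum_{a=0}^q(-1)^a\chi_{i_a}\,\db\chi_{i_0}\wedge\dots\wedge\widehat{\db\chi_{i_a}}\wedge\dots\wedge\db\chi_{i_q}$$
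is alternating in $\sigma$, has compact support in $D_\sigma$, and satisfies $|w_\sigma|\lesssim t_\sigma$. From $\sum_l\chi_l=1$ we obtain
\begin{equation}\label{whit}
\db w_\sigma=(q+1)!\,\db\chi_{i_0}\wedge\dots\wedge\db\chi_{i_q}=\sum_lw_{l\sigma}.
\end{equation}
Let $H_\sigma$ be the Hilbert space of square integrable holomorphic sections of $E$ over $D_\sigma$. We suppress the restriction maps $H_\sigma\to H_{l\sigma}$, and we omit all terms indexed by tuples whose intersection is empty.

\begin{proposition}\label{descent}
For $\sigma\in J^{q+1}$ with $q\geq1$, there are linear maps $u_\sigma$ from $H_\sigma$ to $E$-valued $(0,q-1)$-forms on $X$ with the following properties. They are alternating in $\sigma$ and $\Gamma$-equivariant, and $\|u_\sigma s\|_p\lesssim t_\sigma\|s\|_{H_\sigma}$. For $i\in J$ and $s\in H_i$, the section
\begin{equation}\label{Pi}
\Pi_is=\chi_is-\sum_lu_{li}s
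\end{equation}
is holomorphic on $X$, and $\|\Pi_is\|_p\lesssim t_i\|s\|_{H_i}$.
\end{proposition}

\begin{proof}
For $j\in J_0$, Proposition \ref{major} gives an admissible $B_j$ with $B_j\geq1$ on $U_j$ and $\int B_j\,dV\lesssim1$. Define $B_i$ for all $i\in J$ by translation. For $q>n$ put $u_\sigma=0$ and $A_\sigma=\sum_aB_{i_a}$. For $q=n,n-1,\dots,0$ define successively
$$A_\sigma=\sum_{a=0}^qB_{i_a}+\sum_lt_lA_{l\sigma},\qquad f_\sigma s=s\,w_\sigma-\sum_lu_{l\sigma}s .$$
If $q\geq1$, let $u_\sigma s$ be the solution of $\db u=f_\sigma s$ with least norm $\|u\|_{A_\sigma}$. We check by descending induction that this solution exists and that
\begin{equation}\label{ind}
\|f_\sigma s\|_{A_\sigma}\lesssim t_\sigma\|s\|_{H_\sigma},\qquad\|u_\sigma s\|_{A_\sigma}\lesssim t_\sigma\|s\|_{H_\sigma}.
\end{equation}

All the sums are finite. So $A_\sigma$ is admissible, and $\int A_\sigma dV\lesssim1$ by Lemma \ref{part}. The weights $A_\sigma$ are symmetric in $\sigma$ and equivariant. The forms $f_\sigma s$ are alternating and equivariant by induction, and the minimal solutions inherit both properties by uniqueness.

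The form $f_\sigma s$ is closed if $q=n$, for reasons of degree. If $q<n$, then \eqref{whit} gives
$$\db f_\sigma s=\sum_ls\,w_{l\sigma}-\sum_l\Big(s\,w_{l\sigma}-\sum_{l'}u_{l'l\sigma}s\Big)=\sum_{l,l'}u_{l'l\sigma}s=0,$$
because the last summand is antisymmetric in $l$ and $l'$.

Since $A_\sigma\geq1$ on $D_\sigma$, we have $\|s\,w_\sigma\|_{A_\sigma}\lesssim t_\sigma\|s\|_{H_\sigma}$. For the other part of $f_\sigma s$ we distinguish two cases.

Case 1: $p=1$. The pointwise Cauchy--Schwarz inequality and Lemma \ref{part} give
$$\Big\|\sum_lu_{l\sigma}s\Big\|_{A_\sigma}^2\leq\sum_lt_l^{-1}\|u_{l\sigma}s\|_{A_{l\sigma}}^2\lesssim t_\sigma^2\|s\|_{H_\sigma}^2\sum_lt_l\lesssim t_\sigma^2\|s\|_{H_\sigma}^2 .$$

Case 2: $p<1$. The sum has a bounded number of terms, and $A_\sigma\gtrsim A_{l\sigma}$ for each of them. The same bound follows from the triangle inequality.

This proves the first estimate in \eqref{ind}. Lemma \ref{solve} then gives $u_\sigma s$ and the second estimate. For $q=0$, the closed form $f_is$ is the holomorphic section $\Pi_is$. The $L^p$ bounds follow from \eqref{holder}.
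\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G\geq0$ be an invariant function. Unfolding the integrals and using Lemma \ref{part}, we get
\begin{equation}\label{unfold}
\sum_{j\in J_0}t_j\int_{B(x_j,2R)}G\,dV=\int_{X/\Gamma}G\sum_{i\in J}t_i\mathbf 1_{B(x_i,2R)}\,dV\lesssim\int_{X/\Gamma}G\,dV .
\end{equation}
Under our hypotheses $t_j^p\approx t_j$. Hence, for $F\in A^p(X/\Gamma,E)$, inequality \eqref{mean} yields
\begin{equation}\label{sample}
\sum_{j\in J_0}t_j^p\sup_{U_j}|F|^p\lesssim\|F\|_p^p .
\end{equation}
By Proposition \ref{descent}, the series $f=\sum_{j\in J_0}\Pi_jF$ converges in $A^p(X,E)$. By equivariance, Lemma \ref{part} and \eqref{sample},
$$\sum_{i,l\in J}\int_{\mathcal F}|u_{li}F|^pdV=\sum_{j\in J_0}\sum_{l\in J}\int_X|u_{lj}F|^pdV\lesssim\|F\|_p^p ,$$
where $\mathcal F$ is any measurable fundamental set for $\Gamma$. As $p\leq1$, the series $\sum_{i,l}u_{li}F$ converges absolutely almost everywhere. Its sum is zero, since $u_{li}F=-u_{il}F$. Therefore \eqref{Pi} gives
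\begin{equation}\label{repro}
\Theta f=\sum_{i\in J}\Pi_iF=\sum_{i\in J}\chi_iF=F .
\end{equation}

Next we expand $F$ in each chart. For $j\in J_0$ write $F=F_je_j$ on $U_j$. For a multi-index $\alpha$ put $\langle\alpha\rangle=\prod_a(\alpha_a+1)$, and define
$$a_{j\alpha}(F)=C_3t_j2^{-|\alpha|}\frac{\langle\alpha\rangle}{\pi^n}\int_{\D^n}F_j\bar z^\alpha d\lambda,\qquad g_{j\alpha}=\frac{2^{|\alpha|}}{C_3t_j}\,\Pi_j(z^\alpha e_j).$$
Since $\|z^\alpha e_j\|_{H_j}\lesssim2^{-|\alpha|}$, we can choose $C_3$ so that $\|g_{j\alpha}\|_p\leq1$. The Taylor series of $F_j$ converges uniformly on $D_j$, so $\Pi_jF=\sum_\alpha a_{j\alpha}(F)g_{j\alpha}$. Moreover,
\begin{equation}\label{coef}
\sum_\alpha|a_{j\alpha}(F)|^p\lesssim t_j^p\Big(\int_{U_j}|F|\,dV\Big)^p .
\end{equation}
Now \eqref{atoms} follows from \eqref{sample}, \eqref{repro} and \eqref{coef}.

Assertion (1) is immediate from \eqref{atoms}. Furthermore, \eqref{atoms} factors the identity of $A^p(X/\Gamma,E)$ through $\ell^p$, so this space is isomorphic to a complemented subspace of $\ell^p$. Every infinite dimensional complemented subspace of $\ell^p$ is isomorphic to $\ell^p$, by Pe\l czy\'nski \cite{P} for $p=1$ and by Stiles \cite{S} for $0<p<1$. This proves (2).

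Finally, let $p=1$. The definition of $a_{j\alpha}$ and the bound \eqref{coef} make sense for every $F\in L^1(X/\Gamma,E)$. By \eqref{unfold}, $\sum_{j,\alpha}|a_{j\alpha}(F)|\lesssim\|F\|_1$. Thus $F\mapsto\sum_{j,\alpha}a_{j\alpha}(F)\,\Theta g_{j\alpha}$ is the projection required in (3).
\end{proof}

We can now justify Remark \ref{rem-all}.

\begin{proposition}\label{alls}
Assume the hypotheses of Theorem \ref{main} with $p=1$, and let $X/\Gamma$ be compact. There is a $\Gamma$-equivariant operator $P$ which is a bounded projection of $L^s(X,E)$ onto $A^s(X,E)$ for every $1\leq s\leq\infty$.
\end{proposition}

\begin{proof}
Here $J_0$ is finite, and constants may depend on $\Gamma$. Define $a_{i\alpha}$ and $g_{i\alpha}$ for all $i\in J$ by translation, and put $Pf=\sum_{i,\alpha}a_{i\alpha}(f)g_{i\alpha}$. This operator is dominated by a multiple of the kernel
$$\sum_{i\in J}G_i(x)\mathbf 1_{U_i}(y),\qquad G_i=\sum_\alpha2^{-|\alpha|}\langle\alpha\rangle|g_{i\alpha}| .$$
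The integral of this kernel in $x$ is bounded, because $\|G_i\|_1\lesssim1$. The translates of $U_x$ have bounded overlap, so \eqref{mean} gives
$$\sum_{i\in J}G_i(x)\lesssim\sum_{i\in J}\int_{U_x}G_i\,dV\lesssim\sum_{j\in J_0}\|G_j\|_1 .$$
Hence the integral in $y$ is bounded too. By Schur's test, $P$ maps $L^s$ boundedly into $A^s$.

Let $f\in A^s(X,E)$. By \eqref{mean}, $f$ is bounded, and so are its Taylor coefficients in all the charts. Thus, for every $x$,
$$\sum_{i,l}\int_{U_x}|u_{li}f|\,dV\lesssim\sum_{i,l,\alpha}\int_{U_x}|u_{li}(z^\alpha e_i)|\,dV\lesssim\sum_{j\in J_0}\sum_{l,\alpha}\|u_{lj}(z^\alpha e_j)\|_1<\infty .$$
As in \eqref{repro}, we conclude that $Pf=\sum_i\Pi_if=f$.
\end{proof}

\section{Coverings of compact manifolds and bounded domains in $\C^n$}\label{sec-app}

\subsection{Preliminaries}

\begin{lemma}\label{taylor}
Suppose that there are $s,M>0$ such that each point of $X$ is the centre of a chart onto $s\B$, with a frame $e$ of $E$, in which $\psi=-\log|e|^2$ and $dV$ satisfy
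$$\|\psi\|_{C^3}\leq M,\qquad\ddb\psi\geq M^{-1}\beta,\qquad M^{-1}d\lambda\leq dV\leq M\,d\lambda .$$
Then $(X,E,dV)$ has bounded geometry.
\end{lemma}

\begin{proof}
By Taylor's formula, $\psi=2\operatorname{Re}h+\sum\psi_{a\bar b}(0)z_a\bar z_b+O(|z|^3)$, where $h$ is a holomorphic quadratic polynomial. The frame $\exp(h)\,e$ has weight $\varphi=\psi-2\operatorname{Re}h$. This weight is comparable to $|z|^2$ on a polydisc whose radius depends only on $n$, $s$ and $M$. It remains to rescale that polydisc.
\end{proof}

\subsection{Completeness of Poincar\'e series and complemented Bergman spaces}

\begin{proof}[Proof of Theorem \ref{cover}]
Since $K_Y$ is ample, there is a volume form $dV=v\,d\lambda$ on $Y$ with $\Ric(dV)<0$. Give $E=K_Y^m$ the metric
$$|g\,(dz_1\wedge\dots\wedge dz_n)^m|^2=|g|^2v^{-m}.$$
Then $\omega=-m\Ric(dV)$. So \eqref{curv} holds with equality for $p=2/m\leq1$, and $\|f\|_p^p=\int|f|^{2/m}$.

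Pull these data back to the universal covering $\widetilde Y$. By compactness of $Y$ and Lemma \ref{taylor}, they have bounded geometry. Apply Theorem \ref{main} with $\Gamma=\pi_1(Y)$. We obtain $\tilde f\in A^p(\widetilde Y,E)$, linear in $F$, with $\Theta\tilde f=F$ and $\|\tilde f\|_p^p\leq C\|F\|_p^p$.

Write $X=\widetilde Y/\Gamma'$, and let $f=\sum_{\gamma\in\Gamma'}\gamma\cdot\tilde f$. Then $\|f\|_p\leq\|\tilde f\|_p$, and the sum of $f$ over the fibres of $\pi$ is $F$. By \eqref{mean} on $X$, the form $f$ is bounded. Hence it belongs to $L^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{domain}]
Take the biholomorphically invariant volume form $dV=K_D\,d\lambda$. For $x\in D$ use $\Phi_x$ as a chart, and let $G=\Phi_x(D)$. Since $s\B\subset G\subset\B$, we have $K_{\B}\leq K_G\leq K_{s\B}$ on $s\B$. Thus $K_G\approx1$ on $\frac s2\B$, with constants depending on $n$ and $s$.

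The inequality $|K_G(z,w)|^2\leq K_G(z)K_G(w)$ and Cauchy's estimates now bound $\log K_G$ in $C^3(\frac s4\B)$. The Bergman metric of $G$ at $z$, evaluated on a vector $\xi$, equals
$$K_G(z)^{-1}\sup\big\{|\partial_\xi g(z)|^2:\ g\in A^2(G),\ g(z)=0,\ \|g\|_2\leq1\big\}.$$
Testing on affine functions gives $\ddb\log K_G\gtrsim\beta$ on $\frac s4\B$.

For (1), let $E$ be the trivial bundle with metric $K_D^{-2/p}$. On $\Phi_x^{-1}(s\B)$, a branch of $(\det\Phi_x')^{2/p}$ is a frame with weight $\frac2p\log K_G$. So Lemma \ref{taylor} applies. Condition \eqref{curv} holds with equality, and $L^p(D,E)$ is the unweighted space $L^p(D)$. The space $A^p(D)$ is infinite dimensional because it contains the polynomials. Theorem \ref{main} with trivial $\Gamma$ gives (1).

For (2), let $E$ be the $m$th power of the canonical bundle, with metric $K_D^{-m}$. In the chart its standard frame has weight $m\log K_G$, so Lemma \ref{taylor} applies again. We have $\Ric(dV)=-\omega/m\geq-\omega/2$. A discrete subgroup of ${\rm Aut}(D)$ acts properly discontinuously and preserves these data. Hence Theorem \ref{main} applies with $p=1$.
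\end{proof}

\section{The $\db$ equation on manifolds with bounded geometry}\label{sec-dbar}

\begin{proof}[Proof of Theorem \ref{dbar}]
We use Lemma \ref{part} with trivial $\Gamma$, so that each $U_j$ meets a bounded number of the others. For $s\geq p$ put
$$[f]_s=\Big(\sum_j\|f\|_{L^s(U_j)}^p\Big)^{1/p}.$$
Then $\|f\|_p\approx[f]_p\lesssim[f]_s$.

We first improve the local integrability of $f$. By the Bochner--Martinelli--Koppelman formula, a compactly supported $(0,q)$-current $g$ on $\C^n$ satisfies $g=\db\mathcal Kg+\mathcal K\db g$. Here $\mathcal K$ is convolution with a kernel of size $O(|z|^{1-2n})$. Let $\mathcal K_j$ denote this operator in the chart and frame on $U_j$. Choose $\eta_j\in C_c^\infty(U_j)$ with $\eta_j=1$ on $D_j$ and $|\eta_j|+|d\eta_j|\lesssim1$. For closed $f$ set $\mathcal Tf=\sum_j\eta_j\mathcal K_j(\chi_jf)$. Then
$$f-\db\mathcal Tf=\sum_j\big(\eta_j\mathcal K_j(\db\chi_j\wedge f)-\db\eta_j\wedge\mathcal K_j(\chi_jf)\big).$$
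This form is again closed. By Young's inequality,
$$[\mathcal Tf]_t+[f-\db\mathcal Tf]_t\lesssim[f]_s\qquad\text{if }\ 0\leq\frac1s-\frac1t\leq\frac1{2n+2}.$$
After $n+1$ such steps we have $f=\db v+f'$, with $f'$ closed and $\|v\|_p+[f']_2\lesssim\|f\|_p$.

We may assume that $f'\neq0$. Apply Proposition \ref{major} to the points $x_j$ and the numbers $c_j=\|f'\|_{L^2(U_j)}^p$. The resulting $A$ satisfies
$$\|f'\|_A^2\leq\sum_{j:\,c_j>0}c_j^{2/p}c_j^{1-2/p}=[f']_2^p,\qquad\int_XA\,dV\lesssim[f']_2^p .$$
By Lemma \ref{solve} and \eqref{holder}, $f'=\db u'$ with $\|u'\|_p\lesssim[f']_2$. Then $u=v+u'$ is the required solution.
\end{proof}

\section{A remark on the sharpness of the curvature condition}\label{sec-sharp}

We prove the two assertions of Remark \ref{rem-sharp}. Let $X=\B$ and $dV=(1-|z|^2)^{-n-1}d\lambda$. Let $E$ be the $l$th power of the restriction of the tautological bundle of $\mathbb{CP}^n$, with the $SU(n,1)$-invariant metric $(1-|z|^2)^l$. By homogeneity these data have bounded geometry, and
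$$\Ric(dV)=-\frac{n+1}{l}\,\omega,\qquad\|f\|_p^p=\int_{\B}|f|^p(1-|z|^2)^{pl/2-n-1}d\lambda .$$
The means of $|f|^p$ over spheres increase with the radius. Hence $A^p(\B,E)=\{0\}$ whenever $pl\leq2n$.

For $n=1$ and $l=2$, the bundle $E$ is the canonical bundle of the disc, and it has no nonzero integrable holomorphic section. A compact Riemann surface of genus at least two has nonzero holomorphic $1$-forms. So completeness fails for $m=1$.

Now fix $0<p\leq1$, and let $n\geq2$ and $l=\lfloor2n/p\rfloor>n+1$. By Borel \cite{Bo}, there is a torsion-free cocompact lattice $\Gamma\subset SU(n,1)$. Put $Y=\B/\Gamma$. Kodaira's vanishing theorem and Hirzebruch's proportionality principle \cite{H} give
$$\dim H^0(Y,E)=\chi(Y,E)=c_Y\binom{l-1}{n},$$
where $c_Y>0$ is proportional to the volume of $Y$. Thus $A^p(Y,E)\neq\{0\}=A^p(\B,E)$, and $\Theta$ is not surjective. Since $(n+1)/l\to p/2$ as $n\to\infty$, no constant larger than $p/2$ can be used in Theorem \ref{main} in all dimensions.

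\end{document}
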